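# Compatible but unbounded: The Calabi–Yau equation in dimension six and higher

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Let $(X,\Omega)$ be any closed symplectic manifold of dimension six or more. This article constructs an $\Omega$-compatible almost complex structure and an unbounded sequence of symplectic forms, all compatible with it and cohomologous to $\Omega$, whose volume forms converge smoothly to a volume form. The a priori estimates that Donaldson conjectured for the Calabi–Yau equation in dimension four therefore fail on every closed symplectic manifold of higher dimension. This answers a question of Tosatti and Weinkove. The forms can be written locally as integrals over a family of subvarieties that is pseudoholomorphic for many almost complex structures at once.

## 1. Introduction

Let $X$ denote a closed manifold of dimension $2n$ with a symplectic form $\Omega$. An almost complex structure $J$ is *tamed* by $\Omega$ if $\Omega(v,Jv)>0$ for all $v\neq0$. It is *compatible* with $\Omega$ if, in addition, $\Omega(\cdot,J\cdot)$ is symmetric. Given a tamed $J$ and a volume form $\sigma$, the Calabi–Yau equation asks for a $J$-compatible symplectic form $\omega$ with

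$$\omega^n=\sigma\quad\text{and}\quad[\omega]=[\Omega].\tag{1.1}$$

Yau [Y] proved $C^\infty$ a priori bounds for $\omega$ when $(\Omega,J)$ is Kähler. Donaldson [D] conjectured that such bounds hold for every tamed $J$ when $n=2$. Tosatti, Weinkove and Yau [TWY, Remark 1.1] raised the possibility that they hold in all dimensions, and Tosatti and Weinkove posed this as Question 2.2 of [TW1].

Equation (1.1) has at most one solution, so the issue is whether the bounds are locally uniform as $(\Omega,J,\sigma)$ varies in the $C^\infty$ topology. The formulation in [TW1] asks for bounds that depend smoothly on these data. The following theorem shows that such bounds fail on every manifold when $n\geq3$, even with $\Omega$ and $J$ fixed and compatible.

**Theorem 1**: *Let $(X,\Omega)$ be a closed symplectic manifold of dimension $2n\geq6$. There exist an $\Omega$-compatible almost complex structure $J$, a smooth, positive volume form $\sigma$, and a sequence $\{\omega_k\}$ of $J$-compatible symplectic forms cohomologous to $\Omega$ with the following properties:*

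- *The volume forms $\omega_k^n$ converge to $\sigma$ in $C^\infty$.*
- *$\sup_X|\omega_k|\to\infty$.*
- *Equation (1.1) has no smooth, $J$-compatible solution for this $\sigma$.*

*The forms $\omega_k$ agree with $\Omega$ outside a ball that can be chosen in advance.*

The theorem does not settle Donaldson's original conjecture in dimension four. Section 3b shows where $n\geq3$ enters the analysis.

The construction has a description that resembles the idea of Taubes [T], which Gromov [Gr1] used earlier for $\mathbb{CP}^2$: a weighted integral of the currents defined by $J$-holomorphic subvarieties is closed and of type $(1,1)$. Such an integral depends only on the subvarieties and the weight. If the same subvarieties are holomorphic for many almost complex structures, then the integral has type $(1,1)$ for all of them.

The subvarieties used here are the complex hyperplanes in $\mathbb C^n$ with real normal vector. They are holomorphic for an infinite dimensional family of almost complex structures, and (1.1) reduces to a real Monge–Ampère equation for their integrals. Pogorelov [P] discovered that the latter equation has solutions that are singular along a line. The proof closes such a line into a circle by dividing by a symmetry of the moduli space. This symmetry does not preserve the standard complex structure, but it does preserve a non-integrable member of the family. The quotient is then embedded in a Darboux ball.

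Section 1a describes the forms and states three propositions, and Section 1b deduces Theorem 1 from them. Sections 2, 3 and 4 prove the three propositions in turn.

The closest earlier results on (1.1) are affirmative. Weinkove [W] obtained the estimates for almost Kähler 4-manifolds with small Nijenhuis tensor. In all dimensions, [TWY] reduces the estimates to an exponential integral bound for a scalar potential, and Guo and Phong [GP] weaken this to an $L^1$ bound. The estimates are also proved in [TWY] under a curvature condition that holds near the Fubini–Study structure on $\mathbb{CP}^n$. Theorem 1 shows that these extra hypotheses cannot be dropped when $n\geq3$, even on $\mathbb{CP}^n$. One motive for Donaldson's conjecture was the question of whether tamed implies compatible in dimension four. This is the subject of [T], and a solution in general is given in the preprint [O].

Other ingredients of the proof also have precedents. Torus symmetry is used to reduce (1.1) to a real Monge–Ampère equation in [TW2] and [FLSV]. The 4-manifold $V$ in Section 4 is that of Geiges [Ge] and Mitsumatsu [M]. Ginzburg [Gi] used Gromov's h-principle to place a similar 4-manifold in $\mathbb R^6$.

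The conventions are as follows. Throughout, $m=n-1\geq2$. The indices $a,b$ run from $0$ to $m$, and $i,j$ run from $1$ to $m$. The Hessian of a function is denoted by $\nabla^2$. The letter $C$ denotes a positive constant whose value can change between appearances.

### a) The forms

The description has four parts.

*Part 1*: Let $x=(x_0,\dots,x_m)$ denote coordinates on the half space in $\mathbb R^n$ where $x_0>0$. Give them the weights

$$w_0=1,\qquad w_1=\tfrac23,\qquad w_2=\dots=w_m=\tfrac56 .\tag{1.2}$$

The sum of the weights is $\frac{5n}6$. For $t>0$, let $L_t$ denote the linear map that multiplies each $x_a$ by $t^{w_a}$. The functions $s_i=x_0^{-w_i}x_i$ are invariant under $L_t$.

Let $B$ denote the open unit ball in $\mathbb R^m$, and let $D$ denote the set of points $x$ with $s\in B$. A function $\psi$ on $B$ defines the function

$$u_\psi(x)=x_0^{5/6}\,\psi(s)\tag{1.3}$$

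on $D$. These are precisely the functions that obey $u\circ L_t=t^{5/6}u$ for all $t$.

Where $\psi$ is smooth, define a symmetric $n\times n$ matrix $H(\psi)$ by

$$H_{00}=\tfrac5{36}\,(s\cdot\nabla\psi-\psi)+\tfrac1{12}\,s_1\partial_1\psi,\qquad H_{01}=\tfrac16\,\partial_1\psi,\qquad H_{ij}=\partial_i\partial_j\psi,\tag{1.4}$$

with $H_{0i}=0$ for $i\geq2$. Say that $\psi$ is *admissible* if it is smooth and bounded on $B$ and $H(\psi)$ is everywhere positive definite.

*Part 2*: Set $\rho=\frac12(3+\sqrt5)$. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ has eigenvalues $\rho$ and $\rho^{-1}$. Thus there is a lattice $\Lambda_0\subset\mathbb R^2$ on which $\operatorname{diag}(\rho,\rho^{-1})$ acts by this matrix. Given $\varepsilon>0$, set $\Lambda=\Lambda_0\oplus(\varepsilon\mathbb Z)^{n-2}$. This lattice is preserved by $A=\operatorname{diag}(\rho,\rho^{-1},1,\dots,1)$. Set $\lambda=\rho^6$, so that $A=\lambda^{-5/6}L_\lambda$.

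Use $\theta=(\theta_0,\dots,\theta_m)$ for the linear coordinates on $\mathbb R^n/\Lambda$. The map

$$g(x,\theta)=(L_\lambda x,\,A\theta)\tag{1.5}$$

generates a free and proper action of $\mathbb Z$ on $D\times(\mathbb R^n/\Lambda)$. Let $Y$ denote the quotient. The map $s:Y\to B$ is proper; its fibers are torus bundles over a circle. Let $K\subset Y$ denote the fiber over $0$.

**Proposition 1.1**: *There are an almost complex structure $J$ and a volume form $\nu$ on $Y$ with the following property. Let $\psi$ be a smooth function on an open subset of $B$. Then the 1-form $\alpha_\psi=\sum_a\partial_au_\psi\,d\theta_a$ descends to the corresponding part of $Y$, and $\omega_\psi=d\alpha_\psi$ obeys the following:*

- *$\omega_\psi$ is compatible with $J$ wherever $H(\psi)$ is positive definite.*
- *$\omega_\psi^n=\det H(\psi)\,\nu$.*
- *$\omega_\psi\big(\tfrac{\partial}{\partial x_a},J\tfrac{\partial}{\partial x_b}\big)=x_0^{-5/6}\,\partial_a\partial_bu_\psi$.*

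This proposition is proved in Section 2.

*Part 3*: The next proposition supplies forms of this sort that degenerate along $K$ while their volume form stays fixed.

**Proposition 1.2**: *There are admissible functions $\psi_1,\psi_2,\dots$ and a bounded, continuous function $\psi_*$ on $B$ such that*

- *$\det H(\psi_k)=1$ for each $k$.*
- *$\psi_k\to\psi_*$ uniformly on $B$, and in $C^\infty$ on compact subsets of $B-\{0\}$.*
- *$\psi_*(0)=0$.*

This proposition is proved in Section 3. Its first two bullets imply that $H(\psi_*)$ is positive definite with determinant $1$ on $B-\{0\}$.

*Part 4*: The last proposition places the model in the given manifold.

**Proposition 1.3**: *Let $\psi$ be admissible, and let $U\subset X$ be a non-empty open set. If $\varepsilon$ is sufficiently small, then the part of $Y$ where $|s|<\frac34$ has an embedding in $U$ that pulls back $\Omega$ to a positive constant multiple of $\omega_\psi$.*

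This proposition is proved in Section 4.

### b) The proof of Theorem 1

The proof has four parts.

*Part 1*: This part defines $J$ and $\omega_k$. Fix a smooth function $\chi:B\to[0,1]$ that equals $1$ where $|s|\leq\frac14$ and $0$ where $|s|\geq\frac12$. Set

$$\phi_k=\chi\,\psi_k+(1-\chi)\,\psi_* .\tag{1.6}$$

The functions $\phi_k$ converge to $\psi_*$ in $C^\infty$ where $\frac14\leq|s|\leq\frac12$. They are therefore admissible for large $k$. Discard finitely many terms so that all are admissible.

Apply Proposition 1.3 with $\psi=\phi_1$ and with $U$ the chosen ball, and identify the $|s|<\frac34$ part of $Y$ with its image. The theorem is unaffected when $\Omega$ is multiplied by a positive constant, so assume that $\Omega=\omega_{\phi_1}$ on this image.

The almost complex structure from Proposition 1.1 is $\Omega$-compatible there. The bundle of $\Omega$-compatible complex structures has contractible fibers. Consequently, there is an $\Omega$-compatible $J$ on $X$ that agrees with the model structure where $|s|\leq\frac23$.

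The 1-form $\alpha_{\phi_k}-\alpha_{\phi_1}$ is supported where $|s|\leq\frac12$. Extend it by zero to $X$ and set

$$\omega_k=\Omega+d(\alpha_{\phi_k}-\alpha_{\phi_1}).\tag{1.7}$$

This form equals $\omega_{\phi_k}$ where $|s|<\frac34$, and it equals $\Omega$ outside the set where $|s|\leq\frac12$. It is thus a $J$-compatible symplectic form in the class of $\Omega$.

*Part 2*: Define $\sigma$ to be $\nu$ where $|s|<\frac34$ and $\Omega^n$ elsewhere. This is a smooth, positive volume form because $\Omega^n=\nu$ where $\frac12\leq|s|<\frac34$.

The forms $\omega_k^n$ and $\sigma$ agree except where $\frac14\leq|s|\leq\frac12$. On this set, $\omega_k^n=\det H(\phi_k)\,\nu$, and $\det H(\phi_k)\to1$ in $C^\infty$. This proves the first bullet of the theorem. It also shows that $\int_X\sigma=\int_X\Omega^n$.

*Part 3*: The matrix $H(\psi_k)$ is positive definite, so its determinant is at most $H_{00}\det\nabla^2\psi_k$. At $s=0$, this says that

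$$1\leq\tfrac5{36}\,|\psi_k(0)|\,\det\nabla^2\psi_k(0).\tag{1.8}$$

Since $\psi_k(0)\to0$, the norm of $\nabla^2\psi_k(0)$ tends to infinity. Apply the third bullet of Proposition 1.1 at a point of $K$ with $x=(1,0,\dots,0)$ to obtain the second bullet of the theorem.

*Part 4*: Suppose that $\omega$ is a smooth, $J$-compatible solution of (1.1). On $X-K$, the forms $\omega_k$ converge pointwise to a $J$-compatible form $\omega_*$ with $\omega_*^n=\sigma$. Each of the positive forms $(\frac12(\omega+\omega_k))^n$ has integral $\int_X\sigma$. Fatou's lemma therefore gives

$$\int_{X-K}\big(\tfrac12(\omega+\omega_*)\big)^n\leq\int_X\sigma .\tag{1.9}$$

Let $\mu_1,\dots,\mu_n$ denote the eigenvalues of the Hermitian form defined by $\omega_*$ relative to that defined by $\omega$. Their product is $1$, and the integrand in (1.9) is $\prod_l\frac12(1+\mu_l)$ times $\sigma$. This is at least $\sigma$, with equality only when every $\mu_l$ is $1$. As $K$ has measure zero, it follows that $\omega=\omega_*$ on $X-K$.

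The metric $\omega(\cdot,J\cdot)$ is positive definite along $K$. The third bullet of Proposition 1.1 now gives $\partial_0^2u_{\psi_*}\geq C^{-1}$ at all points near $(1,0,\dots,0)$ that are off the $x_0$-axis. By continuity, $u_{\psi_*}-x_0^2/(2C)$ is convex on a segment of the axis itself. This is impossible because $u_{\psi_*}$ vanishes on the axis. The third bullet of the theorem follows. ∎

## 2. Integration over the moduli space

This section describes the subvarieties and their integrals, and then proves Proposition 1.1.

### a) The subvarieties

Let $f$ be a smooth, positive function on $D$. Define an almost complex structure $J_f$ on $D\times\mathbb R^n$ by

$$J_f\frac{\partial}{\partial x_a}=f\,\frac{\partial}{\partial\theta_a},\qquad J_f\frac{\partial}{\partial\theta_a}=-f^{-1}\frac{\partial}{\partial x_a}.\tag{2.1}$$

The case $f=1$ is the standard complex structure.

Given a unit vector $\xi\in\mathbb R^n$ and real numbers $y$ and $z$, let $Z_{\xi,y,z}$ denote the locus in $D\times\mathbb R^n$ where $\xi\cdot x=y$ and $\xi\cdot\theta=z$. Its tangent space is $\xi^\perp\oplus\xi^\perp$, so it is $J_f$-holomorphic *for every $f$*. Integration over it defines the closed current

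$$[Z_{\xi,y,z}]=\delta(\xi\cdot x-y)\,\delta(\xi\cdot\theta-z)\;d(\xi\cdot x)\wedge d(\xi\cdot\theta),\tag{2.2}$$

which has type $(1,1)$ for every $J_f$.

### b) The integral

The next lemma describes the forms that come from weights that are independent of $z$.

**Lemma 2.1**: *Let $u$ be a smooth function on an open subset of $D$, and set $\omega=\sum_{a,b}\partial_a\partial_bu\;dx_a\wedge d\theta_b$. Then $\omega$ is locally a weighted integral of the currents in (2.2). It is closed, and it has type $(1,1)$ for every $J_f$. It is compatible with every $J_f$ where $\nabla^2u$ is positive definite.*

*Proof of Lemma 2.1*: The claims are local, so assume that $u$ is a compactly supported function on $\mathbb R^n$. Fourier inversion in polar coordinates writes

$$u(x)=\int_{S^{n-1}}h_\xi(\xi\cdot x)\,d\xi,\qquad h_\xi(y)=(2\pi)^{-n}\operatorname{Re}\int_0^\infty\hat u(r\xi)\,e^{\sqrt{-1}\,ry}\,r^{n-1}dr .$$

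Differentiate twice and use (2.2) to find that

$$\omega=\int_{S^{n-1}}h_\xi''(\xi\cdot x)\;d(\xi\cdot x)\wedge d(\xi\cdot\theta)\;d\xi=\int_{S^{n-1}\times\mathbb R^2}h_\xi''(y)\,[Z_{\xi,y,z}]\;d\xi\,dy\,dz .\tag{2.3}$$

Thus $\omega$ is closed and has type $(1,1)$. By (2.1), the bilinear form $\omega(\cdot,J_f\cdot)$ is

$$\sum_{a,b}\partial_a\partial_bu\,\big(f\,dx_a\otimes dx_b+f^{-1}\,d\theta_a\otimes d\theta_b\big).\tag{2.4}$$

This is positive definite when $\nabla^2u$ is. ∎

The weight in (2.3) is allowed to change sign. Positivity of the forms used here comes from the convexity that is established in Section 3.

### c) Proof of Proposition 1.1

*Step 1*: The map $g$ permutes the subvarieties $Z_{\xi,y,z}$ because $A$ is a multiple of $L_\lambda$. It preserves $J_f$ precisely when $f(x)A=f(L_\lambda x)L_\lambda$, which is to say when $f\circ L_\lambda=\lambda^{-5/6}f$. This fails for $f=1$ and holds for $f=x_0^{-5/6}$. Let $J$ denote the almost complex structure on $Y$ that is defined by the latter function. Set

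$$\nu=n!\;x_0^{-5n/6}\,dx_0\wedge d\theta_0\wedge\dots\wedge dx_m\wedge d\theta_m .$$

This form is $g$-invariant because $\det L_\lambda=\lambda^{5n/6}$ and $\det A=1$.

*Step 2*: Write $u=u_\psi$. Then $\partial_au\circ L_t=t^{5/6-w_a}\,\partial_au$. Meanwhile, $g^*d\theta_a=\lambda^{w_a-5/6}\,d\theta_a$. It follows that $\alpha_\psi$ descends to $Y$. Its exterior derivative is the form in Lemma 2.1, so the third bullet of the proposition follows from (2.4).

*Step 3*: Let $E=\sum_aw_ax_a\partial_a$ denote the generator of the maps $L_t$. The homogeneity of $u$ and of its derivatives gives

$$Eu=\tfrac56\,u,\qquad\nabla^2u(E,\partial_a)=(\tfrac56-w_a)\,\partial_au .$$

Use the first identity to eliminate $x_0\partial_0u$ from $\nabla^2u(E,E)$. The result is

$$\nabla^2u(E,E)=-\tfrac5{36}\,u+\sum_iw_i(1-w_i)\,x_i\,\partial_iu .$$

A comparison with (1.4) shows that $H(\psi)$ is the matrix of $\nabla^2u$ at $x_0=1$ in the basis $(E,\partial_1,\dots,\partial_m)$. This basis has determinant $1$ there. By homogeneity, $\nabla^2u$ is positive definite precisely where $H(\psi)$ is, and

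$$\det\nabla^2u_\psi=x_0^{-5n/6}\,\det H(\psi).\tag{2.5}$$

The first bullet of the proposition now follows from Lemma 2.1, and the second from (2.5). ∎

## 3. The potentials

This section proves Proposition 1.2. By (2.5), the equation to be solved is

$$\det\nabla^2u=x_0^{-5n/6}.\tag{3.1}$$

Let $\mu$ denote the measure $x_0^{-5n/6}dx$ on $D$.

### a) Facts about the real Monge–Ampère equation

The Monge–Ampère measure $\mathrm{MA}(u)$ of a convex function $u$ assigns to a Borel set the volume of its image under the subdifferential of $u$. It equals $\det\nabla^2u\,dx$ where $u$ is smooth. Call $u$ a *subsolution* if $\mathrm{MA}(u)\geq\mu$ and a *solution* if $\mathrm{MA}(u)=\mu$.

The following standard facts hold on convex open subsets of $D$, as they do for any measure with a smooth, positive density. See [Gu] and [F].

**Fact 1**: The maximum of two subsolutions is a subsolution. So is a locally uniform limit of subsolutions, and so is the sum of a subsolution and a convex function.

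**Fact 2**: On a closed ball in $D$, there is a continuous solution with any given continuous boundary values. It is no smaller than any subsolution with the same boundary values.

**Fact 3** (Caffarelli [Ca]): Let $u$ be a solution and let $\ell\leq u$ be an affine function. If the set $\{u=\ell\}$ has more than one point, then it has no extreme point in the open domain.

**Fact 4**: A strictly convex solution is smooth.

**Fact 5** (Pogorelov [P]): Let $u$ be a smooth solution, and let $\ell$ be an affine function such that $\{u<\ell\}$ lies in a given compact subset of the domain. Then $(\ell-u)|\nabla^2u|\leq C$ on $\{u<\ell\}$. The constant depends only on the compact subset and on a $C^1$ bound for $u-\ell$ there.

### b) Two barriers

Suppose that $\nabla^2\psi\geq\tau I$ at some point, with $\tau>0$. Then $H(\psi)$ is positive definite there if $H_{00}>\tau^{-1}H_{01}^2$, and in this case

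$$\det H(\psi)\geq\tau^m\,\big(H_{00}-\tau^{-1}H_{01}^2\big).\tag{3.2}$$

*Part 1*: Take $\psi=|s|^2-\kappa$ with $\kappa>0$, on the whole of $\mathbb R^m$. Then

$$H_{00}=\tfrac5{36}(|s|^2+\kappa)+\tfrac16s_1^2,\qquad H_{01}=\tfrac13s_1,\qquad\tau=2 .$$

It follows that $H(\psi)$ is positive definite and that

$$\det H(|s|^2-\kappa)\geq\tfrac5{36}\,2^m\kappa .\tag{3.3}$$

In particular, $u_\psi$ is convex on the half space. When $\kappa=1$, the set where it is negative is $D$, so $D$ is convex. The boundary of $D$ consists of the origin and the smooth hypersurface $\Gamma$ where $|s|=1$.

*Part 2*: Take $\psi=|s|^{4/3}$. Where $s\neq0$,

$$H_{00}=\tfrac5{108}|s|^{4/3}+\tfrac19s_1^2|s|^{-2/3},\qquad H_{01}=\tfrac29s_1|s|^{-2/3},\qquad\tau=\tfrac49|s|^{-2/3}.$$

Thus $H_{00}-\tau^{-1}H_{01}^2=\frac5{108}|s|^{4/3}$. It follows that $H(\psi)$ is positive definite and that

$$\det H(|s|^{4/3})\geq\tfrac5{108}\,\big(\tfrac49\big)^m\,|s|^{(4-2m)/3}.\tag{3.4}$$

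The right hand side has a positive lower bound on $B-\{0\}$ because $m\geq2$. This is the step that fails in dimension four.

The function $u_\psi$ is continuous, and it is convex on every segment that misses the $x_0$-axis. Such segments are dense, so $u_\psi$ is convex. The axis has $\mu$-measure zero. Consequently, there exists $c_1\geq1$ such that $c_1x_0^{5/6}|s|^{4/3}$ is a subsolution on $D$.

### c) The Dirichlet problem

**Lemma 3.1**: *For each $c\in[0,c_1]$, there is a continuous function $\psi^c$ on the closure of $B$ with the following properties:*

- *$\psi^c=c$ on $\partial B$, and $u^c=x_0^{5/6}\psi^c(s)$ is a convex solution on $D$.*
- *If $c\leq c'$, then $\psi^c\leq\psi^{c'}\leq\psi^c+(c'-c)$.*
- *There exists $c_*\in(0,c_1]$ such that $\psi^{c_*}(0)=0$ and $\psi^c(0)<0$ for all $c<c_*$.*

*Proof of Lemma 3.1*: The proof has three steps.

*Step 1*: Let $\mathcal S_c$ denote the set of continuous, convex functions on $D\cup\Gamma$ that are subsolutions on $D$ and are at most $c\,x_0^{5/6}$ on $\Gamma$. Convexity on the slices where $x_0$ is constant shows that these functions are at most $c\,x_0^{5/6}$ everywhere.

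The function $c+2c_1(|s|^2-1)$ has the form $2c_1(|s|^2-\kappa)$ with $\kappa\geq\frac12$. By (3.3), the determinant of its matrix $H$ is at least $\frac5{18}(2c_1)^n>1$. It therefore defines an element of $\mathcal S_c$ via (1.3).

Let $u^c$ denote the pointwise supremum of $\mathcal S_c$. This function is convex, and

$$x_0^{5/6}\big(c+2c_1(|s|^2-1)\big)\leq u^c\leq c\,x_0^{5/6}.\tag{3.5}$$

It follows that $u^c$ is continuous on the closure of $D$, with value $c\,x_0^{5/6}$ on $\Gamma$ and value $0$ at the origin. It is also a locally uniform limit of finite maxima of elements of $\mathcal S_c$. Fact 1 thus gives $u^c\in\mathcal S_c$.

*Step 2*: Replace $u^c$ on a closed ball in $D$ by the solution with the same boundary values. By Fact 2, this does not decrease $u^c$. The new function is convex, as can be seen by comparing one-sided derivatives where a line crosses the boundary sphere. It is a subsolution because the sphere has $\mu$-measure zero. It therefore lies in $\mathcal S_c$, and so it equals $u^c$. This proves that $u^c$ is a solution.

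The weights sum to $\frac{5n}6$, so the maps $u\mapsto t^{-5/6}\,u\circ L_t$ preserve $\mathcal S_c$. They consequently fix $u^c$, and $u^c$ has the form (1.3). This gives the first bullet.

*Step 3*: If $c\leq c'$, then $\mathcal S_c\subset\mathcal S_{c'}$. The function $-x_0^{5/6}$ is convex, so Fact 1 also puts $u^{c'}-(c'-c)x_0^{5/6}$ in $\mathcal S_c$. These two observations give the second bullet.

The restriction of $u^c$ to the $x_0$-axis is $\psi^c(0)\,x_0^{5/6}$. This is convex, so $\psi^c(0)\leq0$. The barrier from Part 2 of Section 3b lies in $\mathcal S_{c_1}$, and so $\psi^{c_1}(0)=0$.

Meanwhile, $\psi^0(0)<0$. Otherwise the non-positive convex function $u^0$ would have an interior zero. It would then vanish identically and could not be a solution. The function $c\mapsto\psi^c(0)$ is continuous by the second bullet. Take $c_*$ to be its smallest zero. ∎

### d) Strict convexity

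**Lemma 3.2**: *Let $\ell\leq u^c$ be an affine function, and let $\Sigma$ denote the set of points in the closure of $D$ where $u^c=\ell$. Suppose that $\Sigma$ meets $D$ and has more than one point. Then $\Sigma$ is the non-negative $x_0$-axis, and $\psi^c(0)=0$.*

*Proof of Lemma 3.2*: The proof has two steps.

*Step 1*: This step uses a standard boundary argument to show that $\Sigma$ misses $\Gamma$. Suppose to the contrary that $q\in\Sigma\cap\Gamma$. Fix $q'\in\Sigma\cap D$, and let $I$ denote the segment from $q'$ to $q$. This segment is transverse to $\Gamma$ because $D$ is convex.

The restriction of $u^c-\ell$ to $\Gamma$ is smooth and non-negative, and it vanishes at $q$. Its value at a nearby point $r\in\Gamma$ is therefore at most $C|r-q|^2$. By convexity, the same bound holds on the segment from $q'$ to $r$. Radial projection from $q'$ to $\Gamma$ is smooth near the midpoint of $I$, and it sends the points of $I$ to $q$. It follows that

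$$0\leq u^c-\ell\leq C\operatorname{dist}(\cdot,I)^2\tag{3.6}$$

near this midpoint.

Let $Q$ denote a box centered at the midpoint, with a small, fixed length along $I$ and with width $h$ in each of the $m$ orthogonal directions. Apply (3.6) on the box of twice the size. This bounds the subgradients of $u^c-\ell$ on $Q$ by $Ch^2$ in the direction of $I$ and by $Ch$ in the other directions. Thus $\mathrm{MA}(u^c)(Q)\leq Ch^{m+2}$. Since $\mu(Q)\geq C^{-1}h^m$, this is a contradiction for small $h$.

*Step 2*: The set $\Sigma$ is closed and convex, and it contains no line. It therefore has an extreme point, and it is the sum of its recession cone and the convex hull of its extreme points [R, Theorem 18.5].

Step 1 and Fact 3 leave the origin as the only possible extreme point. Thus $\Sigma$ is a union of rays from the origin. As $w_i<1$ for all $i\geq1$, the only such ray in the closure of $D$ is the $x_0$-axis. The function $\psi^c(0)\,x_0^{5/6}$ is then affine, and so $\psi^c(0)=0$. ∎

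### e) Proof of Proposition 1.2

Choose a strictly increasing sequence of values of $c$ that converges to $c_*$. Let $\psi_1,\psi_2,\dots$ denote the corresponding functions $\psi^c$, and set $\psi_*=\psi^{c_*}$. Write $u_k$ and $u_*$ for the associated functions on $D$. Lemma 3.1 shows that $\psi_k\to\psi_*$ uniformly and that $\psi_*(0)=0$.

Since $\psi_k(0)<0$, Lemma 3.2 shows that $u_k$ is strictly convex. It is smooth by Fact 4. Its Hessian is non-negative and obeys (3.1), so it is positive definite. Thus $\psi_k$ is admissible and $\det H(\psi_k)=1$.

It remains to prove smooth convergence away from the axis. Fix a point $q\in D$ off the axis, a small closed ball in $D$ centered at $q$, and an affine function $\ell\leq u_*$ with equality at $q$. By Lemma 3.2, equality holds only at $q$. Thus there exists $h>0$ with $u_*\geq\ell+3h$ on the boundary of the ball.

For large $k$, the convex set $\{u_k<\ell+2h\}$ lies in this ball, and $\ell+2h-u_k\geq h$ on a fixed neighborhood of $q$. The functions $u_k$ are convex and locally uniformly bounded, so their gradients are uniformly bounded on the ball. Fact 5 now bounds $\nabla^2u_k$ near $q$ independently of $k$.

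Equation (3.1) is then uniformly elliptic near $q$. The Evans–Krylov and Schauder estimates give $k$-independent bounds for all derivatives on a smaller neighborhood. It follows that $u_k\to u_*$ in $C^\infty$ there. ∎

## 4. The embedding

This section proves Proposition 1.3.

### a) Action coordinates

Let $V$ denote the quotient of $\{(p_0,p_1)\in\mathbb R^2:p_0<0\}\times(\mathbb R^2/\Lambda_0)$ by the group generated by

$$(p_0,p_1,\theta_0,\theta_1)\mapsto(\rho^{-1}p_0,\ \rho\,p_1,\ \rho\,\theta_0,\ \rho^{-1}\theta_1).\tag{4.1}$$

Give $V$ the exact symplectic form $d(p_0\,d\theta_0+p_1\,d\theta_1)$. The function $p_0p_1$ is invariant, and it identifies $V$ with $N\times\mathbb R$, where $N$ is the mapping torus of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

**Lemma 4.1**: *If $\psi$ is admissible, then $(x,\theta)\mapsto(p=\nabla u_\psi(x),\theta)$ defines an embedding of $Y$ in $V\times(\mathbb R\times\mathbb R/\varepsilon\mathbb Z)^{n-2}$ that pulls back $\sum_adp_a\wedge d\theta_a$ to $\omega_\psi$.*

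*Proof of Lemma 4.1*: The domain $D$ is convex and $\nabla^2u_\psi$ is positive definite. Thus $\nabla u_\psi$ is an injective local diffeomorphism.

A ray that starts in $D$ and points in the positive $x_0$ direction stays in $D$. Along it, $u_\psi$ is strictly convex and at most $Cx_0^{5/6}$. These two properties force $p_0=\partial_0u_\psi<0$.

By Step 2 of Section 2c, the map intertwines $g$ with (4.1), extended by the identity on the remaining coordinates. It therefore descends to an injective local diffeomorphism of the quotients. It pulls back $\sum_ap_a\,d\theta_a$ to $\alpha_\psi$. ∎

### b) Embedding $V$ in $\mathbb R^6$

The next lemma uses the following theorem of Gromov; see [Gr2, Section 3.4.2] and [EM, Theorem 12.1.1].

*Let $V$ be a connected, non-compact, exact symplectic manifold of dimension at most $2d-2$. Suppose that $V$ has a smooth embedding in $\mathbb R^{2d}$ whose differential is homotopic, through fiberwise injective bundle maps, to a map that preserves the symplectic forms. Then $V$ has an embedding in $\mathbb R^{2d}$ that pulls back the standard symplectic form to the given one.*

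**Lemma 4.2**: *Let $V'\subset V$ be an open set with compact closure. There is a disk $\Delta\subset\mathbb R^2$ such that $V'\times\Delta$, with the product form, has a symplectic embedding in $\mathbb R^6$ with bounded image.*

*Proof of Lemma 4.2*: The proof has three steps.

*Step 1*: The tangent spaces to the tori in $V$ form a Lagrangian subbundle of $TV$. This subbundle is pulled back from an oriented bundle over the circle, so it is trivial. It follows that $TV$ is trivial as a symplectic vector bundle.

The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)-I$ has determinant $-1$, so $H_1(N;\mathbb Z)=\mathbb Z$. By Poincaré duality on $N$, the group $H^2(V;\mathbb Z)$ is also $\mathbb Z$. In particular, it has no torsion.

*Step 2*: Every closed, orientable 3-manifold embeds in $\mathbb R^5$ by a theorem of Hirsch [H]. The normal bundle of such an embedding is trivial because its Euler class vanishes. Thus $V\times\mathbb R^2=N\times\mathbb R^3$ has an embedding $\iota$ onto an open subset of $\mathbb R^6$. Compose with a reflection if necessary so that $\iota$ preserves the symplectic orientations.

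Along $V\times\{0\}$, the differential of $\iota$ turns the product symplectic form into a map from $V$ to $GL^+(6,\mathbb R)/Sp(6,\mathbb R)$. The latter space is homotopy equivalent to $SO(6)/U(3)=\mathbb{CP}^3$. Since $V$ has the homotopy type of a 3-dimensional complex, the homotopy class of this map is determined by an element of $H^2(V;\mathbb Z)$.

Twice this element is $\pm c_1(TV\oplus\mathbb R^2)$, because the boundary map $\pi_2(SO(6)/U(3))\to\pi_1(U(3))$ is multiplication by $\pm2$. By Step 1, the element is zero. The map is therefore homotopic to the constant map given by the standard form. Lift this homotopy to $GL^+(6,\mathbb R)$ to deform $d\iota$ through isomorphisms to a symplectic bundle map. Restriction to $TV$ verifies the hypothesis of Gromov's theorem with $d=3$.

*Step 3*: Gromov's theorem now gives a symplectic embedding of $V$ in $\mathbb R^6$. Its symplectic normal bundle is a complex line bundle with first Chern class $-c_1(TV)=0$, so this bundle is trivial. The symplectic neighborhood theorem, applied near the closure of $V'$, supplies the disk $\Delta$ and the required embedding. ∎

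### c) Proof of Proposition 1.3

The part of $Y$ where $|s|\leq\frac34$ is compact. Lemma 4.1 embeds it in

$$V'\times\big((-R,R)\times\mathbb R/\varepsilon\mathbb Z\big)^{n-2},$$

where $V'$ has compact closure in $V$. Both $V'$ and $R$ depend only on $\psi$, and not on $\varepsilon$.

Let $\Delta$ denote the disk from Lemma 4.2. Choose $\varepsilon$ so that $2R\varepsilon$ is less than the area of $\Delta$. Each annulus factor then has an area and orientation preserving embedding in $\Delta$. The $|s|\leq\frac34$ part of $Y$ thus embeds symplectically in $(V'\times\Delta)\times\Delta^{n-3}$, and so in a bounded subset of $\mathbb R^6\times\mathbb R^{2n-6}$.

A dilation carries this subset into a ball that is small enough to be identified with a Darboux ball in $U$. The dilation multiplies the symplectic form by a positive constant. ∎
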